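\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\title{Monochromatic products and polynomial sums in finite colorings of $\N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

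\begin{document}
\maketitle

\begin{abstract}
Let $\cP$ be a finite set of rational polynomials vanishing at zero. We prove that every finite coloring of $\N$ admits a monochromatic set $\{x,y,xy,x+P(y):P\in\cP\}$. More generally, we find $x_1,\dots,x_k$ for which all subset products, together with any prescribed finite list of expressions $x_l+P(x_1,\dots,x_{l-1})$ with $P(0)=0$, have one color. This extends the finite sums and products theorem, which is not used in the proof.
\end{abstract}

\section{Introduction}

Much of the work on patterns that mix addition and multiplication goes back to the following conjecture of Hindman \cite{H79}.

\begin{conjecture}\label{conj}
For every $k$ and every finite coloring of $\N$ there are $x_1<\dots<x_k$ whose nonempty subset sums and subset products all have the same color.
\end{conjecture}

Moreira \cite{Mor} found $\{x,xy,x+y\}$, and polynomial versions of it, in every finite coloring, without control of the color of $y$. For two colors, Bowen \cite{Bow} found $\{x_i,\prod_{j\le i}x_j,\sum_{j\le k}x_j:i\le k\}$ and $\{x,y,xy,x+ky\}$. Over $\Q$, Bowen and Sabok \cite{BS} settled the case $k=2$ of the conjecture and Alweiss \cite{Alw} the general case. A proof of Conjecture \ref{conj} itself appeared in a September 2026 preprint of OpenAI \cite{OAI}.

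The sums in that theorem have all their coefficients equal to $1$, so it does not give, for example, $\{x,y,xy,x+y,x+2y\}$. Alweiss, Bowen and Sabok \cite{ABS} obtained $\{x,y,xy,x+iy:i\le k\}$ for two colors. They remark that their argument also allows monomials in $y$, but that they do not know how to extend it to polynomials such as $y^2+y$. We treat all of these patterns together, for any number of colors.

\begin{theorem}\label{main}
Let $k\ge2$, and for $2\le l\le k$ let $\cP_l\subset\Q[X_1,\dots,X_{l-1}]$ be a finite set of polynomials with zero constant term. For every finite coloring of $\N$ there are $x_1<\dots<x_k$ such that
\[
\Big\{\prod_{l\in I}x_l:\emptyset\ne I\subseteq\{1,\dots,k\}\Big\}\cup
\big\{x_l+P(x_1,\dots,x_{l-1}):2\le l\le k,\ P\in\cP_l\big\}
\]
is a monochromatic subset of $\N$. One can take $x_1$ arbitrarily large and each later $x_l$ larger than any prescribed function of $x_{l-1}$.
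\end{theorem}

Taking $\cP_l$ to consist of the subset sums of $X_1,\dots,X_{l-1}$ gives Conjecture \ref{conj}, and hence the main theorems of \cite{Bow} and \cite{OAI}. The case $k=2$ reads as follows. As far as we know, it is new even for two colors.

\begin{corollary}
Let $\cP\subset\Q[X]$ be a finite set of polynomials vanishing at zero. Every finite coloring of $\N$ admits infinitely many monochromatic sets $\{x,y,xy,x+P(y):P\in\cP\}$. In particular, it admits monochromatic sets $\{x,y,xy,x+y,x+2y,\dots,x+ky\}$ for every $k$.
\end{corollary}

\subsection{Techniques}

The overall plan is that of \cite{OAI}. The $x_l$ are products of widely separated random integers over suitable blocks of indices, and a Ramsey argument of Alweiss \cite{Alw} makes their products monochromatic. The law of a block product is described by a divisor weight. The weighted color classes are replaced by bounded models that are locally nilsequences. Finally the variables are rescaled, in the spirit of \cite{Alw}, so that the models stay positive at the required sums. The ordering of the blocks, the weights, the removal of the product conditions by inserting primes, and the use of concatenation and the inverse theorem to reach the models are all ideas from \cite{OAI}. For earlier uses of prime insertion see \cite{Kat,Ric}. We assume no result of \cite{OAI}.

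There are three new ingredients. The first is Proposition \ref{rec}, a simultaneous recurrence theorem for nilsequences sampled along unrelated progressions. It needs only the one-point distribution of each sequence, and it allows polynomial shifts with arbitrary integer coefficients. It takes the place of the lifting of cube symmetries and the nilpotent recurrence theorem in \cite{OAI}. Its proof uses a weight concentrated near a diagonal, as Green and Tao do in their proof of Szemer\'edi's theorem in \cite{GTreg}.

The second is Proposition \ref{count}, a counting result for triangular polynomial patterns in the presence of arbitrary conditions on products. Here we adapt Bergelson's PET induction \cite{Ber}, carrying weights as in \cite{TZpoly}, and the densification method of Conlon, Fox and Zhao \cite{CFZ}.

The third is the choice of scales. A polynomial count can detect structure modulo numbers that do not divide the shifts, while recurrence needs the shifts to be multiples of the modulus of the model. We therefore define each model by projecting onto nilsequences of all moduli at once, and choose the next scale only afterwards.

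\section{Background information}

We write $[n]=\{1,\dots,n\}$ and $t_A=\prod_{j\in A}t_j$. Fix a nonprincipal ultrafilter on $\N$. Limits are taken along it, and a statement holds for \textbf{most} indices if it holds on a member of it. The letter $\rho$ denotes a prime. Given $w$, let $W=\prod_{\rho\le w}\rho$ and $U=\{t\in\N:\gcd(t,W)=1\}$. An integer is \textbf{smooth} if its prime factors are at most $w$.

Let $\zeta_N$ be the probability measure on $U$ proportional to $t^{-1-1/N}$. Under $\zeta_N$ the valuations of $t$ at different primes are independent. For $\sigma\in U$, the law of $\sigma t$ is $\zeta_N$ conditioned on the multiples of $\sigma$, a set of measure $\sigma^{-1-1/N}$. As $N\to\infty$, the measure $\zeta_N$ leaves every finite set and becomes invariant in total variation under translation by $W$.

A \textbf{family} is a uniformly bounded sequence $f=(f_N)$ of real functions on $U$, extended by zero to $\Z$. Put $\E_sf(s)=\lim_N\int f_N\,d\zeta_N$ and $\langle f,g\rangle=\E_sf(s)g(s)$. This mean is uniform modulo every $\sigma\in U$, and
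\begin{equation}\label{dilate}
\E_tf(\sigma t+r)=\E_s\,\sigma\one_{s\equiv r\ (\mathrm{mod}\ \sigma)}f(s)\qquad(\sigma\in U,\ r\in W\Z).
\end{equation}
Modulo null families, the families form $L^\infty$ of the Loeb space of the measures $\zeta_N$, on which $W\Z$ acts by measure preserving translations. For $a\in W\Z$ and families $f_\omega$, $\omega\in\{0,1\}^d$, put
\[
[f_\omega]_a=\lim_R\E_{h\in[R]^d}\E_s\prod_\omega f_\omega(s+a\,\omega\cdot h),
\qquad \|f\|_{d,a}=[f,\dots,f]_a^{1/2^d}.
\]
These are the Host--Kra seminorms. We use the following standard facts \cite{HK,Host,TZcon}.

\begin{lemma}\label{hk}\
\begin{enumerate}
\item The averages of $\prod_{\omega\ne0}f_\omega(s+a\,\omega\cdot h)$ over $h\in h_0+[R]^d$ converge in $L^2$ as $R\to\infty$, uniformly in $h_0$, to a limit independent of $h_0$. We call it the \textbf{dual function}.
\item $|[f_\omega]_a|\le\prod_\omega\|f_\omega\|_{d,a}$.
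\item Average $\E_s\prod_\omega f(s+\omega\cdot h)$ successively over $h_1,\dots,h_d$, where each $h_i$ is the difference of two independent samples from asymptotically invariant measures on a subgroup of $W\Z$ containing $a$. The limit lies between $0$ and $\|f\|_{d,a}^{2^d}$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Tao--Ziegler]\label{concat}
For all $d$ and $\delta>0$ there are $J$ and $\delta'>0$ with the following property. If $|g|\le1$ and $\|g\|_{d,a_j}\ge\delta$ for nonzero $a_1,\dots,a_J\in W\Z$, then $\|g\|_{2d-1,\gcd(a_i,a_j)}\ge\delta'$ for some $i\ne j$.
\end{theorem}

Indeed, the Bessel inequality \cite[Theorem 1.23]{TZcon} says that for $|g|\le 1$ and finitely many symmetric progressions $Q_j$ of rank one, $\E_{i,j}\|g\|_{U^{2d-1}_{\varepsilon Q_i+\varepsilon Q_j}}\le\varepsilon$ implies $\E_j\|g\|_{U^d_{Q_j}}\le c_d(\varepsilon)$, where $c_d(\varepsilon)\to0$ as $\varepsilon\to0$. Choose $\varepsilon$ with $c_d(\varepsilon)<\delta$ and $J>2/\varepsilon$, take $Q_j=a_j\cdot\{-R,\dots,R\}$, and let $R\to\infty$.

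A \textbf{nilmanifold} is a quotient $X=G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice, equipped with a rational filtration and a smooth metric. An \textbf{orbit} in $X$ is the image of a polynomial sequence $\Z\to G$ adapted to the filtration. All sequences whose logarithms are polynomials of a given bounded degree are adapted to a single filtration, obtained by repeating the terms of the lower central series. With the topology of pointwise convergence, the orbits in $X$ form a compact nilmanifold
\[
\cO(X)=\operatorname{poly}(\Z,G_\bullet)/\operatorname{poly}(\Z,\Gamma_\bullet),
\]
and the evaluation maps $\cO(X)\to X$ are induced by homomorphisms; see \cite{GTreg,HKbook}.

A \textbf{subnilmanifold} is a closed set $Y=Hx$, where $H\le G$ is closed and connected. The group $H$ is determined by $Y$, and $\mu_Y$ denotes the unique $H$-invariant probability measure on $Y$. The distance $\dist$ between two probability measures is the supremum of their difference on $1$-Lipschitz functions. A \textbf{horizontal character} is a continuous homomorphism $G\to\R/\Z$ that vanishes on $\Gamma$.

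\begin{theorem}[Leibman \cite{Lei}]\label{leib}
For every polynomial orbit $g:\Z^j\to X$ there is $e\in\N$ such that, on each coset of $e\Z^j$, the orbit lies in a subnilmanifold and is equidistributed in it along all F\o lner sequences.
\end{theorem}

Since subnilmanifolds are connected, the equidistribution persists on cosets of smaller finite index subgroups. For $g\in\cO(X)$ let $\mu(g;e,r)$ be the limiting distribution of $g(eu+r)$, $u\in\N$, and let $\mu(g)=\mu(g;1,0)$. The next result is \cite[Theorem 2.9]{GT} with the length of the orbit sent to infinity.

\begin{theorem}[Green--Tao]\label{gt}
For every $X$ and $\delta>0$ there is a finite set of nontrivial horizontal characters such that, whenever $g\in\cO(X)$ and $\dist(\mu(g),\mu_X)>\delta$, one of them is constant along $g$.
\end{theorem}

\begin{definition}
A \textbf{type} is a pair $(X,F)$ with $X$ a nilmanifold and $F:X\to\R$ Lipschitz. Let $E$ be a positive power of $W$. A \textbf{local nilsequence} of type $(X,F)$ and \textbf{modulus} $E$ is a family $\varphi_N(s)=F(g_{N,s}(0))$, where $g_{N,s}\in\cO(X)$ and
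\[
\lim_N\zeta_N\{s:g_{N,s+E}=g_{N,s}(\cdot+1)\}=1.
\]
\end{definition}

Translating by an element of $W\Z$, or replacing $E$ by a higher power of $W$, preserves the type. A Lipschitz function of finitely many local nilsequences is another one, whose type depends only on the function and the original types. Finitely many types $(X_j,F_j)$ can be merged into one: use $\sum_jF_j(x_j)\cos(2\pi y_j)$ on $\prod_j(X_j\times\R/\Z)$, with constant orbits in the circles.

\begin{lemma}\label{inverse}
For all $d$ and $\delta>0$ there are $\gamma>0$ and a type such that, for all $w$ and $E$, every family $|g|\le1$ with $\|g\|_{d,E}\ge\delta$ satisfies $\langle g,\varphi\rangle\ge\gamma$ for some local nilsequence $|\varphi|\le1$ of this type and modulus $E$.
\end{lemma}

\begin{proof}
The inverse theorem of Green, Tao and Ziegler \cite{GTZ} says that a $1$-bounded function on $[R]$ with $U^d[R]$ norm at least $\delta'$ has correlation $\gg_{d,\delta'}1$ with a $1$-bounded nilsequence whose nilmanifold comes from a finite list and whose Lipschitz constant is bounded, both in terms of $d,\delta'$. By Arzel\`a--Ascoli, finitely many types suffice. Merge them.

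By Lemma \ref{hk}(1), $\E_s\|g(s+E\,\cdot)\|_{U^d[R]}^{2^d}\to\|g\|_{d,E}^{2^d}$ as $R\to\infty$. Let $R=R(N)$ tend to infinity along the ultrafilter so slowly that $\zeta_N([(ER)^2])\to0$ and
$\int\|g_N(s+E\,\cdot)\|_{U^d[R]}^{2^d}\,d\zeta_N(s)\ge\delta^{2^d}/2$ for most $N$. Averaging over offsets, we can partition $U$, apart from a negligible initial segment, into progressions of step $E$ and length $R$, so that those on which $g_N$ has norm $\gg_{d,\delta}1$ have total measure $\gg_{d,\delta}1$. The measure $\zeta_N$ is asymptotically uniform on each piece. On the pieces with large norm let $\varphi_N$ be given by the inverse theorem, with the appropriate sign, and elsewhere let it be zero.
\end{proof}

Finally, a \textbf{block} is a set $A\subseteq[n]$ with $|A|\ge2$. Its \textbf{pivot} is $\max A$, and its other elements form its \textbf{tail}. Blocks $A_1,\dots,A_k$ with tails $T_l$ and pivots $i_l$ form a \textbf{chain} if
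$T_1<\dots<T_k<i_1<\dots<i_k$. This terminology and the next lemma are from \cite{OAI}, following \cite{Alw}.

\begin{lemma}\label{ramsey}
Given $k$ and a number of colors, there is $n$ such that every coloring of the subsets of $[n]$ admits a chain $A_1,\dots,A_k$ all of whose nonempty unions have one color.
\end{lemma}

\begin{proof}
By Ramsey's theorem, pass to a large subset of $[n]$ on which the color of a set depends only on its size. Folkman's theorem gives sizes $d_1,\dots,d_k\ge2$ whose nonempty subset sums have one color. Take a chain in this subset with $|A_l|=d_l$.
\end{proof}

\section{Proofs of the main results}

\subsection{A recurrence theorem for nilsequences}

We first record two consequences of Theorem \ref{gt}.

\begin{lemma}\label{equi}
Let $X$ be a nilmanifold.
\begin{enumerate}
\item For each $\delta>0$ there is $K$ such that every $g\in\cO(X)$ has a set of at most $K$ exceptional primes with the following property. If no exceptional prime divides $\sigma\in\N$, then $\dist(\mu(g;\sigma,r),\mu(g))\le\delta$ for all $r\in\Z$.
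\item For every sequence $g_M\in\cO(X)$ there is $e$ such that, for each $r$, the measure $\lim_M\mu(g_M;e',r)$ is the same for all multiples $e'$ of $e$, and equals $\mu_Y$ for a subnilmanifold $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\dim X$, the case of a point being trivial. Let $\eta$ be a nontrivial horizontal character. Write it as an integer multiple of a homomorphism $\eta_0:G\to\R$ with $\eta_0(\Gamma)=\Z$, and choose $\gamma_0\in\Gamma$ with $\eta_0(\gamma_0)=1$. Suppose that $\eta\circ g$ is constant, and lift $g$ to $G$. There is $e_0$, depending only on $\eta$ and $X$, such that $Q(v)=\eta_0(g(e_0v+r))-\eta_0(g(r))$ is integer valued for every $r$. Write $g(r)=a_r\gamma$ with $\gamma\in\Gamma$ and $a_r$ in a fixed compact set. Then $g'_r(v)=a_r^{-1}g(e_0v+r)\gamma^{-1}\gamma_0^{-Q(v)}$ is a polynomial sequence of bounded degree in $\ker\eta_0$. So in $X$ we have
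\begin{equation}\label{descent}
g(e_0v+r)=a_rg'_r(v),
\end{equation}
where $g_r'$ is an orbit in a nilmanifold of smaller dimension that depends only on $X$ and $\eta$.

For (1), take the characters given by Theorem \ref{gt} for $\delta/2$. Suppose one of them is constant along $g$. Declare exceptional the primes dividing $e_0$ and those obtained by induction, with a smaller $\delta$, for $g'_0,\dots,g'_{e_0-1}$. This suffices, since a progression of step coprime to $e_0$ meets all classes modulo $e_0$ equally often and the translations by $a_r$ are uniformly Lipschitz.

Otherwise, for each listed $\eta$ there is $j\ge1$ such that the $j$th difference of $\eta\circ g$ is a nonzero constant $\alpha\in\R/\Z$. Along $\sigma u+r$ the $j$th difference is $\sigma^j\alpha$. If $\alpha$ is rational, declare one prime factor of its denominator exceptional. Then $\sigma^j\alpha\ne0$, so both measures are within $\delta/2$ of $\mu_X$.

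For (2), if some nontrivial $\eta$ is constant along $g_M$ for most $M$, apply induction to \eqref{descent} and pass to the limit of the elements $a_r$. Otherwise, for fixed $e'$ and $r$, each nontrivial $\eta$ is nonconstant along $g_M(e'\cdot+r)$ for most $M$, since constancy there makes a fixed multiple of $\eta$ constant along $g_M$. By Theorem \ref{gt}, all the limits are then $\mu_X$.
\end{proof}

A \textbf{tower} is a sequence of types $(X_j,F_j)$ with $0\le F_j\le1$. Scale the metrics so that each $F_j$ is $1$-Lipschitz, and give $X^{(m)}=X_1\times\dots\times X_m$ the sum metric. For $g\in\cO(X^{(m)})$ and $\sigma\in\N$, call $(g,\sigma)$ \textbf{$(C,m)$-regular} if
\begin{enumerate}
\item[(R1)] $\int|F_j-F_m|\,d\mu(g)\le C2^{-j}$ for all $j\le m$, and
\item[(R2)] $\dist(\mu(g;\sigma e,r),\mu(g;e,r))\le1/m$ for all $e\in[m]$ and $r\in\Z$.
\end{enumerate}
Both conditions are Borel and are invariant under shifts of $g$. The point of the next proposition is that $M$ does not depend on $m$, on the $\sigma_\kappa$, or on the coefficients of the $z_\kappa$.

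\begin{proposition}\label{rec}
Fix towers $(X_{\kappa,j},F_{\kappa,j})_{j\ge1}$ for $\kappa\in[K]$, and $C,D,\delta>0$. There is $M$ such that the following holds for all sufficiently large $m$. If each $(g_\kappa,\sigma_\kappa)$ is $(C,m)$-regular for the $\kappa$th tower, and each $z_\kappa\in\Z[q]$ has degree at most $D$ and vanishes at $0$, then
\[
\lim_R\E_{u\in[R]}\ \min_{q\in[M]}\ \max_\kappa
\big|F_{\kappa,m}(g_\kappa(\sigma_\kappa u+z_\kappa(q)))-F_{\kappa,m}(g_\kappa(\sigma_\kappa u))\big|\le\delta.
\]
\end{proposition}

\begin{proof}
Put $\varepsilon_j=C2^{-j}$. Suppose that for every $M$ there is a counterexample at some level $m_M\ge M$. Extend its orbits by constant orbits at the levels $j>m_M$.

\emph{Step 1: passing to a limit.} Enlarge the filtrations to allow composition with polynomials of degree at most $D$. Let $\Omega=\prod_{\kappa,j}\cO(X_{\kappa,j})$, and let $\Omega_m$ be the product of the factors with $j\le m$. The $M$th counterexample defines
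\[
\xi^M(u)=\big(q\mapsto g_\kappa(\sigma_\kappa u+z_\kappa(q))\big)_\kappa\in\Omega.
\]
Its projection to $\Omega_m$ is a polynomial orbit in $u$ of degree bounded independently of $M$. Put $\lambda_{e,r}=\lim_M\mu(\xi^M;e,r)$ and $\lambda=\lambda_{1,0}$. If $e\mid e'$, then $\lambda_{e,r}$ is the average of the $\lambda_{e',r'}$ with $r'\equiv r\pmod e$. By Lemma \ref{equi}(2) there are $e_1\mid e_2\mid\cdots$ such that, whenever $e_m\mid e$, the image of $\lambda_{e,r}$ in $\Omega_m$ is the Haar measure of a subnilmanifold $Y_{m,r}$ depending only on $m$ and $r\bmod e_m$. Since $q\mid z_\kappa(q)$, (R2) gives
\begin{equation}\label{marg}
\xi_\kappa(q)\text{ and }\xi_\kappa(0)\text{ have the same law under }\lambda_{e,r}\text{ whenever }e\mid q.
\end{equation}

By (R1) and (R2), the functions $F_{\kappa,j}$ converge in $L^1$ of the $\lambda$-law of $\xi_\kappa(0)$ to a Borel function $0\le F_{\kappa,\infty}\le1$, with error at most $\varepsilon_j$. For $j\le\infty$ put
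\[
\Delta_j(\xi,q)=\max_\kappa|F_{\kappa,j}(\xi_\kappa(q))-F_{\kappa,j}(\xi_\kappa(0))|,
\qquad \Delta(\xi)=\inf_{q\ge1}\Delta_\infty(\xi,q).
\]
For $M\ge\max(j,M_0)$, regularity shows that the average over $u$ of $\min_{q\in[M_0]}\Delta_j(\xi^M(u),q)$ is at least $\delta-2KM_0(\varepsilon_j+1/m_M)$. Sending $M$, then $j$, then $M_0$ to infinity, and using \eqref{marg} with $e=1$, we get
\begin{equation}\label{bad}
\int\Delta\,d\lambda\ge\delta.
\end{equation}

\emph{Step 2: a weight near the diagonal.} Fix $m$ and $r$, and write $Y=Y_{m,r}$. Define
\[
\Phi_q(\xi)=\big(\xi,(\xi_\kappa(q))_\kappa\big)\in\Omega_m\times\prod_\kappa X_\kappa^{(m)}.
\]
Choose a linear orbit $a^u\xi_0$ equidistributed in $Y$, and apply Theorem \ref{leib} to $(u,q)\mapsto\Phi_q(a^u\xi_0)$ on the coset containing $(0,0)$. This gives a subnilmanifold $Y^*$ such that, for all large $j$,
\begin{equation}\label{star}
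\Phi_q(Y)\subseteq Y^*\ \text{ for }q\in j!\,\Z,\qquad
\lim_R\E_{q\in j!\cdot[R]}(\Phi_q)_*\mu_Y=\mu_{Y^*}.
\end{equation}
In particular $Y^*$ contains the subnilmanifold $Y^0=\Phi_0(Y)$. Let $H$ be the group of $Y^*$. Convolve $\mu_{Y^0}$ with a continuous probability density on $H$ supported near the identity. The result is $\psi\mu_{Y^*}$ for a continuous $\psi\ge0$ supported near $Y^0$. We may therefore arrange that $\Delta_m(\xi,q)\le\varepsilon_m$ whenever $\psi(\Phi_q\xi)>0$. For bounded Borel $f$ on $\Omega\times\N$ put
\[
\Lambda_r(f)=\lim_j\lim_R\E_{q\in j!\cdot[R]}\int f(\xi,q)\,\psi(\Phi_q\xi)\,d\lambda_{e_m,r}(\xi).
\]

\emph{Step 3: the weight does not change the marginals.} We claim that for bounded Borel $f$,
\begin{equation}\label{same}
\Lambda_r\big(f(\xi)\big)=\int f(\xi)\,d\lambda_{e_m,r},\qquad
\Lambda_r\big(f(\xi_\kappa(q))\big)=\int f(\xi_\kappa(0))\,d\lambda_{e_m,r}.
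\end{equation}
By \eqref{marg} and the boundedness of $\psi$, it is enough to treat continuous $f$ depending on the levels up to some $m'\ge m$. Split $\lambda_{e_m,r}$ into the measures $\lambda_{e_{m'},r'}$ and consider one of them. Applying the construction in \eqref{star} to $\hat Y=Y_{m',r'}$ gives $\hat Y^0\subseteq\hat Y^*$, with groups $\hat H^0\le\hat H$. The map $\pi$ that forgets the levels above $m$ sends $\mu_{\hat Y}$ to $\mu_Y$. Hence it maps $\hat Y^0$ onto $Y^0$, $\hat Y^*$ onto $Y^*$, and $\hat H$ onto $H$.

Let $\operatorname{pr}$ be the projection to $\Omega_{m'}$ or to one of the $X_\kappa^{(m')}$, and let $V=\operatorname{pr}(\hat Y^0)$. By \eqref{marg} and \eqref{star},
$\operatorname{pr}_*\mu_{\hat Y^*}=\operatorname{pr}_*\mu_{\hat Y^0}=\mu_V$.
Thus $\operatorname{pr}(\hat Y^*)=V$ and $\hat H$ preserves $\mu_V$. We must show that $(\psi\circ\pi)\mu_{\hat Y^*}$ also projects to $\mu_V$.

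Any measure on $Y^*$ can be lifted to $\hat Y^*$ by placing the invariant probability measure on each fiber of $\pi$, which is a compact homogeneous space. Lifting commutes with the action of $\hat H$. The lift of $\mu_{Y^0}$ is therefore $\hat H^0$-invariant. Since $\hat H^0$ acts transitively on $V$, this lift projects to $\mu_V$, and so do all its $\hat H$-translates. But $(\psi\circ\pi)\mu_{\hat Y^*}$ is the lift of $\psi\mu_{Y^*}$, so it is an average of these translates. This proves \eqref{same}.

Now average over $r\bmod e_m$. By \eqref{bad} and \eqref{same},
\[
\delta\le\E_r\Lambda_r(\Delta)\le\E_r\Lambda_r(\Delta_\infty)
\le\E_r\Lambda_r(\Delta_m)+2K\varepsilon_m\le(2K+1)\varepsilon_m,
\]
which is false for large $m$.
\end{proof}

\subsection{Counting polynomial patterns}

Fix $k$, the sets $\cP_l$, and an integer $n$. We may assume that the $\cP_l$ are nonempty and do not contain $0$. In this subsection $w$ is large, and $o(1)$ tends to zero as $w\to\infty$, uniformly in all weights, families and scales.

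A \textbf{weight} is a product over finitely many primes $\rho>w$ of the form
\[
\nu(s)=\prod_\rho\big(1+\beta_\rho(\rho\one_{\rho\mid s}-1)\big),\qquad 0\le\beta_\rho\le n/\rho.
\]
Equivalently, $\nu(s)=\E_\sigma\sigma\one_{\sigma\mid s}$, where $\sigma$ is squarefree and contains each $\rho$ independently with probability $\beta_\rho$. Smooth positive integers $B_1,\dots,B_k$ are \textbf{admissible} if $P(B_1X_1,\dots,B_{l-1}X_{l-1})/B_l$ has coefficients in $W\Z$ for all $l$ and $P\in\cP_l$.

Write $x_l=B_lt_l$, and let $\E_x$ denote $\lim_{N_1}\cdots\lim_{N_k}$ of the expectation over independent $t_l\sim\zeta_{N_l}$. This mean is invariant under adding to $x_l$ any $WB_l\Z$-valued function of $x_1,\dots,x_{l-1}$. Given weights $\nu_l$, functions $g_I:\N\to[0,1]$, and families $f_{l,P}$ indexed by $N_l$ with $|f_{l,P}|\le1+\nu_l$, consider
\begin{equation}\label{T}
\mathcal T=\E_x\prod_{\emptyset\ne I\subseteq[k]}g_I(x_I)\prod_{l}\nu_l(x_l)
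\prod_{l\ge2}\prod_{P\in\cP_l}f_{l,P}\Big(\frac{x_l+P(x_1,\dots,x_{l-1})}{B_l}\Big).
\end{equation}

\begin{proposition}\label{count}
For every $\delta>0$ there are $\gamma>0$, a type, and $w_0$ with the following property. For $w\ge w_0$ and admissible $B_1,\dots,B_k$ there is a power $E$ of $W$, independent of the weights and functions, such that if $|\mathcal T|\ge\delta$, then each $f_{l,P}$ satisfies $|\langle f_{l,P},\varphi\rangle|\ge\gamma$ for some local nilsequence $|\varphi|\le1$ of this type and modulus $E$.
\end{proposition}

The proof introduces two kinds of parameters. A \textbf{prime parameter} $p$ is sampled from the primes in $[R,e^R]$ with probability proportional to $1/p$. A \textbf{shift parameter} $h$ is a multiplier times $\tilde h$, where $\tilde h$ is uniform in $[R]$ or is the difference of two such samples, and the multiplier is a smooth integer times a monomial in the prime parameters. Parameters are introduced in groups. For each group we let $R\to\infty$, inside the averages over earlier groups and outside $\E_x$. We write $\theta$ for the list of parameters and $\E_\theta$ for the resulting finitely additive mean. Modulo any fixed integer, the $p$ and $\tilde h$ are independent, with each $p$ a uniform unit (by Mertens' theorem for progressions) and each $\tilde h$ uniform.

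A \textbf{form of level $j$} is a polynomial $L=x_j+Q(x_1,\dots,x_{j-1})$ with coefficients in the ring $\Q[p^{\pm1},h]$ generated by the parameters. None of our forms depends on $w$. Their denominators are thus invertible modulo the primes occurring in a weight $\nu$, and $\nu(L)$ makes sense.

\begin{lemma}\label{forms}
For fixed distinct forms $L_1,\dots,L_J$ and any weights $\nu^{(1)},\dots,\nu^{(J)}$,
\[
\E_\theta\E_x\prod_i\nu^{(i)}(L_i)=1+o(1).
\]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem the mean factors over the primes $\rho>w$. Modulo $\rho$, each form is uniformly distributed, and two forms of different levels are independent. If two forms of the same level $j$ vanish, so does their difference. This is a fixed nonzero Laurent polynomial not involving $x_j$, so it vanishes with probability $O(1/\rho)$. In either case two given forms vanish together with probability $O(\rho^{-2})$. The terms $\beta_\rho(\rho\one_{\rho\mid L_i}-1)$ have mean zero and are bounded by $n(\one_{\rho\mid L_i}+1/\rho)$. Hence the factor at $\rho$ is $1+O(\rho^{-2})$.
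\end{proof}

By expanding, the lemma also holds with any of the weights $\nu$ replaced by $\bar\nu=(1+\nu)/2$. In particular $\mathcal T=O(1)$.

\begin{lemma}\label{pet}
Fix $l$ and $P\in\cP_l$. There are $C,d\ge1$, a list of parameters $\theta$, and a nonzero polynomial $V\in\Z[p,h]$ independent of $w$ such that, with $B=WB_1\cdots B_k$ and $a(\theta)=BV(\theta)/B_l$,
\[
|\mathcal T|^C\ll\E_\theta\|f_{l,P}\|_{d,a(\theta)}^{2^d}+o(1).
\]
The mean $\E_\theta$ does not depend on the weights or functions.
\end{lemma}

\begin{proof}
\emph{Step 1: removing the functions $g_I$.} Let $\Sigma=\sum_{R\le p\le e^R}1/p$, which tends to infinity. The function $\E_p\,p\one_{p\mid t}$ of $t$ has mean $1$ and variance at most $1/\Sigma$. By \eqref{dilate}, multiplying one of the variables by a prime parameter therefore changes the mean of a bounded function by an amount that vanishes as $R\to\infty$.

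Fix $I$ and $b\in I$. Take prime parameters $p_j$ for $j\in[k]\setminus\{b\}$, and let $p_*=\prod_{j\in I\setminus\{b\}}p_j$. Replace $x_j$ by $p_jx_j$ for $j\ne b$. Using \eqref{dilate}, replace $x_b$ by $x_b/p_*$ and insert the factor $p_*\one_{p_*\mid x_b}$. For large $R$, neither $g_I(x_I)$ nor $\prod_j\nu_j(x_j)$ changes. Apply Cauchy--Schwarz in $x$ with respect to the probability density $\prod_j\nu_j(x_j)$. This removes $g_I$ and creates a second set of primes $p'_j$.

Terms in which some primes coincide are negligible as $R\to\infty$. Indeed, the product of the two inserted factors has mean $\gcd(p_*,p'_*)$, so a group of $i\ge2$ equal primes contributes a factor of at most $\Sigma^{-i}\sum_pp^{\lfloor i/2\rfloor-i}\le\Sigma^{1-i}$. In the other terms, substitute $p_*p'_*x_b$ for $x_b$. If $G$ is the product of the factors other than $g_I$ and the $\nu_j(x_j)$, we get
\[
|\mathcal T|^2\le\E_{p,p'}\E_x\prod_j\nu_j(x_j)\,G(\pi x)G(\pi'x).
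\]
Here $\pi,\pi'$ act coordinatewise, with $\pi_j=p_j$ and $\pi'_j=p'_j$ for $j\ne b$, and $\pi_b=p'_*$, $\pi'_b=p_*$. For $v\in\Z^k$, the Laurent monomial $\prod_j(\pi_j/\pi'_j)^{v_j}$ equals $1$ only if $v$ is a multiple of $\one_I$. In particular, it is not $1$ if $v$ has entries of both signs.

The two copies of each remaining $g_{I'}$ combine to a bounded function of $x_{I'}$. We can therefore repeat this for every $I$, with new primes each time. A fixed power of $|\mathcal T|$ is then bounded by the mean of
\[
\prod_j\nu_j(x_j)\prod_{\pi}\prod_{j\ge2}\prod_{Q\in\cP_j}f_{j,Q}(\pi_jL_{j,Q,\pi}/B_j),
\qquad L_{j,Q,\pi}=x_j+\frac{Q(\pi_1x_1,\dots,\pi_{j-1}x_{j-1})}{\pi_j},
\]
where $\pi$ now runs over all products of one dilation from each step. The coordinates of each $\pi$ are products of disjoint sets of prime parameters.

The forms $x_j$ and $L_{j,Q,\pi}$ are all distinct. Setting the primes equal to $1$ recovers $Q$. A monomial $X^v$ of $Q$ is multiplied by $\pi_j^{-1}\prod_{i<j}\pi_i^{v_i}$, whose exponents have both signs, and so this multiplier determines $\pi$.

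\emph{Step 2: Cauchy--Schwarz moves.} Divide every factor by $2$. The factor attached to a form $L$ of level $j$ is then bounded by its \textbf{majorant} $\bar\nu_j(L)$. A \textbf{system} is a finite set of distinct forms, each carrying such a factor. A form is either \textbf{active} or \textbf{inactive}, and the factor of an inactive form is its majorant. The \textbf{value} of the system is $\E_\theta\E_x$ of the product of the factors. Initially all forms are active.

Let $\Phi_h$ be a group of triangular polynomial substitutions, with $\Phi_{h+h'}=\Phi_h\Phi_{h'}$, where $h$ is a tuple of new shift parameters. The \textbf{move} $\Phi$ makes every form fixed by $\Phi_h$ inactive. It keeps every other form $L$ and adds a copy $L\circ\Phi_h$, with the same function and status. The forms remain distinct: the copies depend on $h$, and setting $h=0$ recovers their originals.

We will use a finite sequence of substitutions that does not depend on $w$. Let $\Pi$ be a positive integer times a monomial in the prime parameters which clears all denominators that occur, and give every shift parameter the multiplier $B\Pi$. Then $\Phi_h$ changes each coordinate by a multiple of $B$, so it preserves $\E_x$. Compose the integrand with $\Phi_h$, average over a box of values of $h$, and apply Cauchy--Schwarz, bounding the fixed factors by their majorants. By Lemma \ref{forms},
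\[
|\text{old value}|^2\le(1+o(1))\cdot(\text{new value}),
\]
where in the new system $h$ is the difference of two samples from the box.

The \textbf{distance} between forms of the same level is the degree in $x$ of their difference, with constants having degree $0$. It satisfies the ultrametric inequality. Forms at distance $0$ are \textbf{parallel}. The \textbf{move at} an active form $L'=x_j+Q(v)$, where $j\ge2$ and $v=(x_1,\dots,x_{j-1})$, is
\[
v\mapsto v+h,\qquad x_j\mapsto x_j+Q(v)-Q(v+h).
\]
It fixes the forms parallel to $L'$. A form $L$ of level $j$ at distance $r\ge1$ from $L'$ is not fixed, and its copy is at distance exactly $r-1$ from $L$.

Any ball of forms of level $j$ can be \textbf{cleared} of active forms by finitely many moves at forms in the ball. For radius $0$ one move suffices. In a ball of radius $r\ge1$, the active forms occupy finitely many balls of radius $r-1$. Clear one of these by induction. During these moves, forms outside the large ball have their copies outside it, and forms inside it have their copies in their own ball of radius $r-1$. So the number of occupied smaller balls drops, and we repeat.

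\emph{Step 3: isolating one function.} Let $f=f_{l,P}$ and fix one form $L_*=L_{l,P,\pi}$. No other form is parallel to it, since the forms are distinct and have no constant terms. First substitute $x_l+hx_1^D$ for $x_l$ everywhere, with $h$ a new shift parameter and $D$ larger than all degrees present. This preserves the value and the property just noted, and makes $L_*$ nonlinear in $x$. Now proceed as follows.
\begin{enumerate}
\item For $j=k,\dots,l+1$, clear a ball containing all forms of level $j$. These moves act on the variables of $L_*$ by translation.
\item Make the move $x_l\mapsto x_l+hx_1$. All active forms now have level $l$, and one of them is at distance $1$ from $L_*$.
\item Suppose the largest distance from $L_*$ to an active form is $r\ge2$. Clear each occupied ball of radius $r-1$ that does not contain $L_*$. This lowers the largest distance. Repeat until it is $1$.
\end{enumerate}
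None of these moves fixes $L_*$ or gives it a parallel copy. If a copy $L\circ\Phi_h$ is parallel to $L_*$, then so is $L$, as we see by setting $h=0$. Hence it is still true that no other form, active or inactive, is parallel to $L_*$. Let $\theta$ be the list of parameters introduced so far.

The other active forms fall into $d\ge1$ parallel classes $L_*+\ell_i(v)+\text{constant}$, where the $\ell_i$ are distinct nonzero linear forms in $v=(x_1,\dots,x_{l-1})$ with coefficients depending only on $\theta$. Make a move at one member of each class in turn, with parameters $h_1,\dots,h_d$. Copies of active forms are now parallel to their originals. At the end the active forms are exactly
\[
L_*-\sum_{i\le d}\omega_i\ell_i(h_i),\qquad\omega\in\{0,1\}^d.
\]
They all carry $f/2$, and no inactive form is parallel to them.

Let $\Psi$ be the product of the inactive factors. Replacing $\Psi$ by $1$ changes the value by $o(1)$. To see this, let $\Phi_h$ translate all $x_j$ with $j\ne l$ and adjust $x_l$ so as to fix $L_*$. It fixes the active forms and no others. By Cauchy--Schwarz, the square of the change is at most $1+o(1)$ times the mean of $(\Psi-1)(\Psi\circ\Phi_h-1)$ against the active majorants. This is $o(1)$ by four applications of Lemma \ref{forms}. Thus, with $s(x)=\pi_lL_*(x)/B_l$,
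\begin{equation}\label{cube}
|\mathcal T|^C\ll\E_\theta\E_{h_1,\dots,h_d}\E_x\prod_\omega
f\Big(s(x)-\sum_i\omega_i\pi_l\ell_i(h_i)/B_l\Big)+o(1).
\end{equation}

Undoing the first substitution, $s(x)$ has the law of $\pi_lt_l+P(\pi_1x_1,\dots,\pi_{l-1}x_{l-1})/B_l$. Modulo each of the boundedly many primes $p\mid\pi_l$, the second term is a nonconstant polynomial in uniform variables, so it takes each value with probability $O(1/p)$. By \eqref{dilate}, the law of $s(x)$ has a $\pi_l$-periodic density of size $O(1)$ with respect to $\E_s$. The steps in \eqref{cube} are multiples of $\pi_lW$, so by Lemma \ref{hk}(3) each class modulo $\pi_l$ makes a nonnegative contribution. We may therefore drop the density at the cost of a constant.

Finally choose a nonzero coefficient $\ell_i^*$ of each $\ell_i$, and put $V=\pi_l\prod_i(\Pi\ell_i^*)$. The group of possible values of each step contains $a(\theta)$, so Lemma \ref{hk}(3) finishes the proof.
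\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
It is enough to treat one pair $l,P$. Use the notation of Lemma \ref{pet}, and put $\nu=\nu_l$, $f=f_{l,P}/2$,
\[
[f_\omega]_*=\E_\theta[f_\omega]_{a(\theta)},\qquad\|g\|_*=[g,\dots,g]_*^{1/2^d}.
\]
Then $\|f\|_*\gg_\delta1$, and $|[f_\omega]_*|\le\prod_\omega\|f_\omega\|_*$ by H\"older's inequality. After multiplication by $B_l$, the vertices $s+a(\theta)\,\omega\cdot h$ become distinct forms, with shift parameters $Bh_i$. So Lemma \ref{forms} gives $\|\nu-1\|_*=o(1)$ and $\|f\|_*\le\|\bar\nu\|_*=1+o(1)$.

\emph{Step 1: bounded families.} We claim that, given $\varepsilon>0$ and $w$ large, every $|g|\le1$ satisfies $\|g-g'\|_*\le\varepsilon$ for a local nilsequence $|g'|\le1$ whose type depends only on $\varepsilon$ and whose modulus $E$ depends only on $\varepsilon$, $w$ and the $B_j$.

Suppose first that $|g|\le1$ and $\|g\|_*\ge\varepsilon/2$. Then $\|g\|_{d,a(\theta)}\ge\varepsilon'$ on a set of $\theta$ of mean at least $2\varepsilon'$, where $\varepsilon'>0$ depends only on $\varepsilon$. The zero set of a nonzero polynomial is null in the $\rho$-adic integers. We can therefore choose $E$, independently of $g$, such that outside a set of mean $\varepsilon'$ the number $a(\theta)$ is nonzero and its smooth part divides $E$. Call $\theta$ good if it lies in the first set and outside the second.

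Sample $\theta_1,\dots,\theta_J$ by iterating the mean, with $\theta_1$ outermost. Each fixed $\rho>w$ divides $a(\theta)$ with probability $O(1/\rho)$, and $a(\theta)=0$ has probability $0$. Given three samples, fix the outermost and sum over the finitely many primes dividing its value of $a$. This shows that the three values share a prime above $w$ with probability $O(\sum_{\rho>w}\rho^{-2})=o(1)$. By Chebyshev's inequality, if $J$ is large in terms of $\varepsilon$, then at least $\varepsilon'J/2$ samples are good with probability at least $1/2$.

For large $w$ we thus obtain any prescribed number of good values $a(\theta_j)$ such that the greatest common divisor of any three divides $E$. Apply Theorem \ref{concat} to disjoint groups of them, and then to the resulting greatest common divisors. Together with Lemma \ref{hk}(3), this gives $\|g\|_{4d-3,E}\gg_\varepsilon1$. By Lemma \ref{inverse}, $\langle g,\varphi\rangle\ge\gamma'$ for a local nilsequence $|\varphi|\le1$ of modulus $E$, where $\gamma'>0$ and the type depend only on $\varepsilon$.

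To prove the claim, start with $g'=0$. While $\|g-g'\|_*>\varepsilon$, apply the above to $(g-g')/2$ and replace $g'$ by the truncation of $g'+\gamma'\varphi$ to $[-1,1]$. This lowers $\|g-g'\|_2^2$ by at least $3\gamma'^2$, so the process stops after $O_\varepsilon(1)$ steps.

\emph{Step 2: densification.} Suppose $|f_\omega|\le2\bar\nu$ for all $\omega$. Let $\cD_\theta$ be the dual function of $(f_\omega/2)_{\omega\ne0}$ with step $a(\theta)$, and let $\cD=\E_\theta\cD_\theta$, defined weakly in $L^2$. Define $\cD^+$ in the same way from $\bar\nu$. Then $|\cD|\le\cD^+$, and $\|\cD^+-1\|_2=o(1)$ by Lemma \ref{forms}. We also claim that
\begin{equation}\label{strong}
\langle\nu-1,\cD^2\rangle=\E_\theta\E_{\theta'}\langle\nu-1,\cD_\theta\cD_{\theta'}\rangle=o(1).
\end{equation}
Write $a=a(\theta)$ and $a'=a(\theta')$. By Lemma \ref{hk}(1) we may shift the boxes defining $\cD_\theta$ and $\cD_{\theta'}$ by $a'u$ and $au$ respectively, uniformly in $u\in\Z^d$. Averaging over $u$ and using Lemma \ref{hk}(2) gives
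\[
|\langle\nu-1,\cD_\theta\cD_{\theta'}\rangle|\le\|\nu-1\|_{d,aa'}\lim_R\E_{h,h'\in[R]^d}
\prod_{\omega\ne0}\big\|f_\omega(\cdot+a\,\omega\cdot h)f_\omega(\cdot+a'\omega\cdot h')\big\|_{d,aa'}.
\]
Apply H\"older's inequality in $\theta,\theta',h,h'$. The $2^d$th power of each seminorm expands into distinct forms. By Lemma \ref{forms}, its mean is $o(1)$ for the first seminorm and $O(1)$ for the others. This proves \eqref{strong}.

If $g_0$ is the truncation of $\cD$ to $[-1,1]$, then $\|\cD-g_0\|_2=o(1)$, and so
\[
\langle f_0/2,\cD\rangle^2\le\langle\bar\nu,\cD^2\rangle=\|\cD\|_2^2+o(1)=\langle g_0,\cD\rangle+o(1).
\]
Thus if $|[f_\omega]_*|\gg_\delta1$, this remains true when $f_0$ is replaced by the $1$-bounded family $g_0$. By symmetry the same holds at any vertex.

Start with $f$ at every vertex and replace it at each vertex other than $0$. Then use Step 1, with $\varepsilon$ small in terms of $\delta$, to replace the bounded families by local nilsequences $g'_\omega$. We still have $|[f,(g'_\omega)_{\omega\ne0}]_*|\gg_\delta1$. Hence for some fixed $\theta$ and $h$, the local nilsequence $\varphi=\prod_{\omega\ne0}g'_\omega(\cdot+a(\theta)\,\omega\cdot h)$ satisfies $|\langle f,\varphi\rangle|\gg_\delta1$.
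\end{proof}

\subsection{Models for the color classes}

Fix a coloring $\chi:\N\to\mathcal C$ with $\mathcal C$ finite, and take $n$ from Lemma \ref{ramsey}. From now on $t_1,\dots,t_n$ are independent with $t_j\sim\zeta_{N_j}$, and $\PP$ denotes the limit $\lim_w\lim_{N_1}\cdots\lim_{N_n}$ of probabilities.

Let $A$ be a block with tail $T$ and pivot $i$, and write $\mathbf N_T=(N_j)_{j\in T}$. The events $\rho\mid t_T$ are independent. Their probabilities are summable and at most $n/\rho$, and $\rho^2\mid t_T$ has probability at most $n^2/\rho^2$. So, outside an event of probability $O(1/w)$, the number $t_T$ equals the product $\sigma$ of its distinct prime factors below a suitable cutoff depending on $w$ and $\mathbf N_T$. Let $\nu_A(s)=\E_\sigma\sigma\one_{\sigma\mid s}$ be the corresponding weight. By \eqref{dilate}, for every family $|g|\le1$,
\begin{equation}\label{law}
\lim_{N_i}\E\,g_{N_i}(t_A)=\langle\nu_A,g\rangle+O(1/w).
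\end{equation}
The same holds jointly for the blocks of a chain, since they are disjoint and all tails precede all pivots.

An \textbf{$A$-family} assigns to each $(w,\mathbf N_T)$ a family indexed by $N_i$. Put $\langle f,g\rangle_A=\lim_w\lim_{\mathbf N_T}\langle f,g\rangle$, with the limits in the order above, and let $\|\cdot\|_A$ be the associated seminorm. Let $\cN_A$ consist of the $A$-families whose members are local nilsequences of a single type, with a modulus depending only on $w$. Different elements may have different types and moduli. This is a vector space that contains the constants and is closed under Lipschitz functions.

\begin{lemma}\label{sample}
Fix $w$ and finitely many local nilsequences of modulus $E$, with orbits $g^\kappa_{N,s}$. Let $\sigma_\kappa\in U$ and $r_\kappa\in W\Z$. For $t\sim\zeta_N$, let $\cL$ be the weak limit of the laws of $(g^\kappa_{N,\sigma_\kappa t+r_\kappa})_\kappa$, and let $\cL^0_\kappa$ be that of $g^\kappa_{N,t}$. Then $\cL$ is invariant under $(g_\kappa)\mapsto(g_\kappa(\cdot+\sigma_\kappa))$. Each $\cL_\kappa^0$ is shift invariant, and agrees with the $\kappa$th marginal of $\cL$ on shift invariant Borel sets.
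\end{lemma}

\begin{proof}
By \eqref{dilate}, for each fixed $v$ the relation $g^\kappa_{N,s+Ev}=g^\kappa_{N,s}(\cdot+v)$ holds with limiting probability $1$ at $s=\sigma_\kappa t+r_\kappa$, as it does at $s=t$. The invariance statements follow on replacing $t$ by $t+E$. As $E$ is coprime to $\sigma_\kappa$, \eqref{dilate} also shows that the average of the $\kappa$th marginal over the shifts by $0,\dots,\sigma_\kappa-1$ is $\cL^0_\kappa$.
\end{proof}

Suppose that $\sigma$ is random and that each prime divides it with probability at most $n/w$. Applying Lemma \ref{equi}(1) to the orbits $g(e\cdot+r)$, $0\le r<e$, shows that for any probability measure $\cL^0$ on $\cO(X)$ not depending on $\sigma$,
\begin{equation}\label{rough}
\E_\sigma\,\cL^0\big\{g:\sup_r\dist(\mu(g;\sigma e,r),\mu(g;e,r))>\delta\big\}=O_{X,e,\delta}(1/w).
\end{equation}
The set in \eqref{rough} is shift invariant.

\begin{lemma}\label{model}
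For every $A$-family $f$ with $0\le f\le\nu_A$ there are $[0,1]$-valued $S_1,S_2,\ldots\in\cN_A$ such that $\|S_j-S_m\|_A\le2\cdot4^{-j}$ for $j\le m$, and
\[
|\langle f-S_m,\varphi\rangle_A|\le4^{-m}\|\varphi\|_A\qquad\text{for all }\varphi\in\cN_A.
\]
\end{lemma}

\begin{proof}
Let $\varphi\in\cN_A$ have type $(X,F)$. By \eqref{dilate} and Lemma \ref{sample},
\[
\langle\nu_A,\varphi\rangle=\E_\sigma\iint F\,d\mu(g;\sigma,0)\,d\cL(g),\qquad
\langle1,\varphi\rangle=\E_\sigma\iint F\,d\mu(g)\,d\cL(g),
\]
where $\cL$ is the limit law of $g_{N,\sigma t}$. Lemma \ref{sample} and \eqref{rough} now give $\langle\nu_A,\varphi\rangle_A=\langle1,\varphi\rangle_A$. In particular $0\le\langle f,\varphi\rangle_A\le\langle1,\varphi\rangle_A$ when $\varphi\ge0$, and $|\langle f,\varphi\rangle_A|\le\|\varphi\|_A$ in general.

Thus $\langle f,\cdot\rangle_A$ is represented by a vector $S$ in the Hilbert space completion of $\cN_A$. Choose $S'\in\cN_A$ within $\varepsilon=4^{-m}/3$ of $S$. For $\varphi=\max(S'-1,0)$ we have
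\[
\|\varphi\|_A^2=\langle S'-1,\varphi\rangle_A\le\langle f-1,\varphi\rangle_A+\varepsilon\|\varphi\|_A\le\varepsilon\|\varphi\|_A.
\]
Similarly $\|\max(-S',0)\|_A\le\varepsilon$. So the truncation $S_m$ of $S'$ to $[0,1]$ is within $4^{-m}$ of $S$.
\end{proof}

We call $(S_m)$ a \textbf{model} of $f$. Its types form a tower.

We now choose powers $b_n,\dots,b_1$ of $W$, as functions of $w$, in this order. As soon as $b_j$ has been chosen for all $j$ in a block $A$, fix a model $(S^{A,q,c}_m)_m$ of
\[
f^{A,q,c}(s)=\nu_A(s)\one_{\chi(qb_As)=c}
\]
for each $q\in\N$ and $c\in\mathcal C$. When we come to $b_a$, the models with $\min A>a$ involve countably many moduli, each a function of $w$. By diagonalization there is a power $E_a=E_a(w)$ of $W$ such that each of them divides $E_a$ for all large $w$. Set
\[
b_a=W^wE_a\,b_{a+1}\cdots b_n.
\]

For $\mathbf q\in\N^n$ put $y_j=q_jb_jt_j$. Given a chain, put $B_l=q_{A_l}b_{A_l}$. For fixed $\mathbf q$ and large $w$, the factor $W^w$ absorbs $q_{A_l}$ and the denominators of each $P\in\cP_l$. Hence in $P(B_1X_1,\dots,B_{l-1}X_{l-1})/B_l$, every monomial containing $X_j$ has coefficient divisible by $E_{\min A_j}$. In particular $B_1,\dots,B_k$ are admissible. For $0\le j<l$ define
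\[
s_j=t_{A_l}+P(0,\dots,0,y_{A_{j+1}},\dots,y_{A_{l-1}})/B_l.
\]
Thus $s_{l-1}=t_{A_l}$, and $B_ls_0$ is the polynomial sum that we want to color. We pass from $s_j$ to $s_{j-1}$ by choosing $q_{\min A_j}$.

\begin{lemma}\label{align}
Let $a\in[n]$ and $\delta>0$, and let $\mathcal Q$ be a finite set of tuples $(q_{a+1},\dots,q_n)$. There is $M_a$ such that, for all large $m$, the following event has $\PP$-probability at least $1-\delta$. There is $q_a\in[M_a]$ such that
\[
\big|S_m^{A_l,q_{A_l},c}(s_{j-1})-S_m^{A_l,q_{A_l},c}(s_j)\big|\le\delta
\]
for all tuples in $\mathcal Q$, all colors $c$, all chains, all $j<l$ with $\min A_j=a$, and all $P\in\cP_l$.
\end{lemma}

\begin{proof}
There are finitely many requirements. Each has the form
\begin{equation}\label{req}
|S_m(t_Tt_i+r+E_az(q_a))-S_m(t_Tt_i+r)|\le\delta,
\end{equation}
where $(S_m)$ is a fixed model for a block with tail $T>a$ and pivot $i$. The number $r\in W\Z$ and the polynomial $z\in\Z[q]$ do not depend on $t_i,\dots,t_n$, and $z$ has bounded degree and vanishes at $0$.

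First consider $K$ such requirements with the same pivot $i$, and let $\delta'>0$. We claim that there is $M$ such that, for all large $m$, some $q_a\in[M]$ satisfies all of them with probability at least $1-\delta'$. Moreover, $M$ and the threshold for $m$ work for arbitrary choices of the $r_\kappa$ and $z_\kappa$ as functions of $w$ and $(N_j,t_j)_{j<i}$.

Apply Proposition \ref{rec} to the towers of these models, with tolerance $\delta\delta'/2$ and $C=4K/(\delta\delta')$. Fix a large $m$, then a large $w$, and then $(N_j,t_j)_{j<i}$. Represent the first $m$ terms of the $\kappa$th model by orbits in $X_\kappa^{(m)}$ with modulus $E_a$. Apply Lemma \ref{sample}, with $\sigma_\kappa$ the product of the $t_j$ over the corresponding tail. Let $\Delta$ be the minimum over $q_a\in[M]$ of the largest left side in \eqref{req}. Then
\[
\lim_{N_i}\E_{t_i}\Delta=\int\min_{q\in[M]}\max_\kappa|F_{\kappa,m}(g_\kappa(z_\kappa(q)))-F_{\kappa,m}(g_\kappa(0))|\,d\cL.
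\]
By the invariance of $\cL$ and Proposition \ref{rec}, this is at most
\[
\delta\delta'/2+\sum_\kappa\cL_\kappa^0\{g:(g,\sigma_\kappa)\text{ is not }(C,m)\text{-regular}\}.
\]
The measures $\cL^0_\kappa$ do not depend on the $t_j$. Average over these and take the remaining limits. By \eqref{rough}, failure of (R2) contributes nothing. For (R1), shift invariance gives
$\iint|F_{\kappa,j}-F_{\kappa,m}|\,d\mu(g)\,d\cL^0_\kappa=\E_s|S_j-S_m|$, whose limit is at most $2\cdot4^{-j}$. By Markov's inequality, failure of (R1) contributes at most $2K/C=\delta\delta'/2$ in total. So the limiting mean of $\Delta$ is at most $\delta\delta'$, which proves the claim.

To combine the pivots, choose $M^{(n)},\dots,M^{(a+1)}$ in this order. Let $M^{(i)}$ be given by the claim with $\delta'=\delta/n$, applied to one copy of each requirement with pivot $i$ for every $v\in[M^{(i+1)}\cdots M^{(n)}]$. Then choose $q^{(a+1)},\dots,q^{(n)}$ in the opposite order. At pivot $i$, use in the copy indexed by $v$ the polynomial
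\[
q\mapsto z\big(q^{(a+1)}\cdots q^{(i-1)}\,q\,v\big),
\]
and let $q^{(i)}\in[M^{(i)}]$ be the least value satisfying all the copies, or $1$ if there is none. For fixed $m$, this number depends only on $w$ and $(N_j,t_j)_{j\le i}$, so the claim applies at every pivot. With probability at least $1-\delta$ all the choices succeed, and then $q_a=\prod_iq^{(i)}$ satisfies every requirement. Take $M_a=\prod_iM^{(i)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $M_n,\dots,M_1$ in this order, writing
\[
\tau_a=\big(12\cdot2^n|\mathcal C|\,M_a\cdots M_n\big)^{-1}\qquad(1\le a\le n+1).
\]
Here $M_a$ is given by Lemma \ref{align} with $\mathcal Q=\prod_{j>a}[M_j]$ and $\delta=\tau_{a+1}/(4n)$. Note that $\tau_1\le\dots\le\tau_{n+1}$ and that none of these numbers depends on $m$. For large $m$, the $n$ events of Lemma \ref{align} all hold with probability at least $3/4$.

Next, a color is unlikely to occur where its model is small. Let $A$ be a block with $\min A=a$, fix $(q_j)_{j\ge a}\in\prod_{j\ge a}[M_j]$ and a color $c$, and write $S=S_m^{A,q_A,c}$. Let $\psi:[0,1]\to[0,1]$ be Lipschitz, equal to $1$ on $[0,\tau_a]$ and to $0$ on $[2\tau_a,1]$. By \eqref{law} and Lemma \ref{model}, for large $m$,
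\[
\PP\big(\chi(y_A)=c,\ S(t_A)\le\tau_a\big)\le\langle f^{A,q_A,c},\psi(S)\rangle_A
\le\langle S,\psi(S)\rangle_A+4^{-m}\le3\tau_a.
\]
The union of all these events has probability at most $1/4$.

With probability at least $1/2$, then, all the events of Lemma \ref{align} hold and none of the latter events does. In that case take the $\mathbf q\in\prod_j[M_j]$ supplied by Lemma \ref{align}. Lemma \ref{ramsey}, applied to $A\mapsto\chi(y_A)$, gives a chain such that all nonempty products of $y_{A_1},\dots,y_{A_k}$ have one color $c$. For each $l$ and $P\in\cP_l$, the function $S_m^{A_l,q_{A_l},c}$ exceeds $\tau_{\min A_l}$ at $s_{l-1}=t_{A_l}$. It changes by at most $\tau_{\min A_l}/(4n)$ from each $s_j$ to $s_{j-1}$. Its value at $s_0$ is therefore at least $\tau_1/2$.

The number of choices of $\mathbf q$, the chain and $c$ is finite and independent of $m$. So there are $\delta>0$ and one such choice for which, for infinitely many $m$, the limiting expectation of
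\[
\prod_{\emptyset\ne I\subseteq[k]}\one_{\chi(\prod_{l\in I}y_{A_l})=c}\ \prod_{l\ge2}\prod_{P\in\cP_l}S_m^{A_l,q_{A_l},c}(s_0)
\]
is at least $\delta$. By the joint form of \eqref{law}, this expectation is the limit, over $w$ and the $N_j$ in the tails, of the count \eqref{T} with
\[
g_I=\one_{\chi=c},\qquad\nu_l=\nu_{A_l},\qquad f_{l,P}=S_m^{A_l,q_{A_l},c}.
\]

Replace the functions $f_{l,P}$ by $f^{A_l,q_{A_l},c}$ one at a time. Suppose that one replacement changes the limit by more than $\delta/(2\sum_l|\cP_l|)$. The difference is a count of the form \eqref{T} in which one function is $f^{A_l,q_{A_l},c}-S_m^{A_l,q_{A_l},c}$. By Proposition \ref{count}, for most $w$ and most values of the tail indices, in the iterated sense, this function has correlation at least $\gamma$ in absolute value with a $1$-bounded local nilsequence. Here $\gamma>0$ and the type are independent of $m$, $w$ and the $N_j$, and the modulus depends only on $w$.

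Whether such a local nilsequence exists depends only on $w$ and the indices in the tail of $A_l$. Choosing one as a function of these, we obtain $\varphi\in\cN_{A_l}$ with $\|\varphi\|_{A_l}\le1$ and
\[
\big|\langle f^{A_l,q_{A_l},c}-S_m^{A_l,q_{A_l},c},\varphi\rangle_{A_l}\big|\ge\gamma.
\]
This contradicts Lemma \ref{model} once $4^{-m}<\gamma$.

Hence, for some $w$ and some values of the tail indices, the count \eqref{T} with $f_{l,P}=f^{A_l,q_{A_l},c}$ is positive. Its integrand is bounded, and the tuples that violate the prescribed growth conditions have $\E_x$-mean zero. So the integrand is positive at some $(x_1,\dots,x_k)$ satisfying those conditions. For this tuple every $x_I$ and every $x_l+P(x_1,\dots,x_{l-1})$ is a positive integer of color $c$.
\end{proof}

\section{Concluding remarks}

The hypothesis on constant terms cannot simply be dropped, since $x$ and $x+1$ have different parities. There is also no version of Theorem \ref{main} for infinite sequences, even for sums and products alone \cite{H80}. By compactness the theorem has a finite form, but our argument gives no bound for it.

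In each of our polynomial sums the largest variable occurs alone and linearly. Moreira's theorem \cite{Mor} also allows sums whose leading term is a product, such as $xy+z$ with $x$ the largest variable, and Bowen \cite{Bow} combines such sums with the individual variables in locally balanced $2$-colorings. Theorem \ref{main} does not cover these patterns. To treat them in the same way, one would need a counting result in which the weight attached to a sum depends on the pivots of other blocks.

\end{document}
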